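# The Limit of Buffering: Tight Cell-Probe Bounds for External Hashing and Predecessor Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a disk with blocks of $B$ keys, logging an insertion costs $1/B$ I/Os. We determine how much more it costs to keep the keys searchable. For query cost $t_q$, put $\kappa=\log n/\log(t_q\log n)$. We prove that membership requires $\Omega((\log\kappa)/B)$ amortized I/Os per insertion, and that predecessor search and range emptiness require $\Omega(\kappa/B)$. Both bounds are unconditional, hold in the cell-probe model with bounded error, and are tight when the cache is polynomially large.

For polylogarithmic query cost the bounds are $\Omega(\log\log n/B)$ and $\Omega(\log n/(B\log\log n))$. The first proves the $\log\log n$ barrier conjectured by Iacono and Pătraşcu. The second shows that hashing and coding cannot improve on buffer trees for ordered search. In this regime, no cell-probe bound above the trivial $\Omega(1/B)$ was known for either problem.

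## 1. Introduction

### Model

Keys have $w$ bits, where $2\log n\le w=O(\log n)$ and logarithms are binary. The disk has $n^{O(1)}$ cells of $b=Bw$ bits. A *probe* (an I/O) reads one cell and may overwrite it. Between operations, the algorithm keeps only the disk and a cache of $M$ words. Computation, cache access, a read-only string of random coins, and the number of insertions so far are free. As in [IP], we assume
$$\log n\le B\le M\le n^{1-\varepsilon}$$
for a constant $\varepsilon>0$. Other constants may depend on $\varepsilon$, and $n$ is large.

A structure has *insertion cost* $t_u$ if every sequence of $n$ insertions, with repeats allowed, makes at most $nt_u$ probes in expectation. It has *query cost* $t_q\ge1$ if, after any sequence of at most $n$ insertions, every query makes at most $t_q$ probes in expectation and errs with probability at most $1/3$.

### Previous results

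**Membership.** Wei, Yi and Zhang [WYZ] asked how far a buffer can reduce the insertion cost of a hash table. They answered this for indivisible keys and $t_q$ very close to 1. In the cell-probe model, Yi and Zhang [YZ] and then Verbin and Zhang [VZ] showed that $t_u\le 1-\Omega(1)$ forces slower queries, the latter proving $t_q=\Omega(\log_B n)$.

The best known bounds are due to Iacono and Pătraşcu [IP], with a simpler construction by Conway, Farach-Colton and Shilane [CFS]. For $2\le\lambda\le B$, one can achieve
$$t_u=O\big((\lambda+\log\log n+\log_{M/B}n)/B\big),\qquad t_q=O(\log_\lambda n).\tag{1}$$
Conversely, $t_u=\lambda/B\le1-\Omega(1)$ implies $t_q=\Omega(\log_\lambda n)$ [IP].

This lower bound says nothing once $t_q\ge\log n$. Iacono and Pătraşcu identified $t_u\in[1/B,\log\log n/B]$ as "the remaining gap in understanding membership". They conjectured that queries cannot be polylogarithmic when $Bt_u=o(\max\{\log\log n,\log_M n\})$.

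**Ordered search.** For $2\le\lambda\le M/B$, buffer trees and tiered LSM trees ([Arge, JNSSK]; see [IP, Theorem 1]) achieve
$$t_u=O\big((\log_\lambda n)/B\big),\qquad t_q=O(\lambda\log n).\tag{2}$$
As reported in [IP], Yi conjectured that such comparison-based bounds are inherent. Iacono and Pătraşcu refuted this for membership, and raised the possibility of similar improvements for predecessor search and range reporting.

Beyond the membership bound, the known lower bounds are in restricted models. Brodal and Fagerberg [BF] treat the comparison model. Yi [Yi] proves $Bt_u\log t_q=\Omega(\log B)$ for range reporting with indivisible keys. See also [WLC] on ordered queries within the logarithmic method. Such restrictions matter: coding was recently shown to beat the indivisibility bound for external sorting in some regimes [LLL].

### New results

Throughout, $c>0$ is a sufficiently small constant and
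$$\kappa=\frac{\log n}{\log(t_q\log n)}.$$

**Theorem 1.** Every membership structure with $t_q\le n^c$ has $t_u=\Omega((\log\kappa)/B)$.

A *prefix query* asks whether some inserted key begins with a given bit string. It is a special case of range emptiness, and one predecessor query answers it.

**Theorem 2.** Every structure for prefix queries with $t_q\le n^c$ has $t_u=\Omega(\kappa/B)$. Hence the same holds for predecessor search and range emptiness.

Neither proof uses deletions. Since constant error is allowed, the theorems also cover approximate membership filters and range filters.

To show that Theorem 1 is tight, we adapt the construction of [CFS].

**Theorem 3.** Suppose $\log n\le t_q\le n^c$ and $M/B$ exceeds a suitable constant. In the standard I/O model there is an always-correct dictionary for $n$ insertions and deletions, with expected query cost $O(t_q)$ and amortized update cost $O((\log\kappa+\log_{M/B}n)/B)$.

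For $M/B=n^{\Omega(1)}$, these results and (2) determine the optimal insertion cost:

| Problem | Range of $t_q$ | Optimal $Bt_u$ | At $t_q=\log^2 n$ |
|---|---|---|---|
| Membership | $\log n$ to $n^c$ | $\Theta(\log\kappa)$ | $\Theta(\log\log n)$ |
| Predecessor, range emptiness | $\log^{1+\Omega(1)}n$ to $n^c$ | $\Theta(\kappa)$ | $\Theta(\log n/\log\log n)$ |

So maintaining order costs exponentially more than hashing. The first row needs only $\log_{M/B}n=O(\log\kappa)$, and the second only $M/B\ge t_q^{\Omega(1)}$. Together with [IP], the first row completes the membership tradeoff for large caches. When $\lambda$ lies between a large constant and $o(\log\log n)$, insertion cost $\lambda/B$ corresponds to query cost $n^{2^{-\Theta(\lambda)}}$.

Two questions remain open. We do not prove the $\log_M n$ term of the conjecture, which matters for small caches and would imply a superlinear sorting lower bound [IP]. For ordered search with $t_q$ close to $\log n$, a gap remains; at $t_q=\log n$ it is a factor of $\log\log n$.

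## 2. Windows and filters

We may assume that $n$ is a power of two. Taking a majority over $O(1)$ independent copies reduces the error to $1/100$. All entropies are conditioned on the coins. Set
$$a_0=\lceil(1-\varepsilon/2)\log n\rceil,$$
so that the cache has $Mw=o(2^{a_0})$ bits.

We use the following standard inequality and its conditional form.

**Fact 4.** Let $A,Z$ be random variables. If $f\ge0$ satisfies $\mathbb E f(a,Z)\le1$ for every fixed $a$, then $\mathbb E\log f(A,Z)\le I(A;Z)\le H(A)$.

It follows by applying Jensen's inequality to $f(A,Z)p(A)p(Z)/p(A,Z)$.

A *window of level $a$* is an aligned interval of $2^a$ consecutive insertions. Consider the probes made by the $n$ insertions. The *level of a probe* is the least level of a window containing both it and the next probe to the same cell. It is $\infty$ if there is no next probe. This is the information-transfer accounting of Pătraşcu and Demaine [PD]. Queries will only be run hypothetically, on copies of the state.

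Let $\ell\ge\max\{48,4\log t_q\}$ be even. Let $J$ be a window of level $a$ inside a window $V$ of level $a+\ell$. The *checkpoints* of $J$ are the midpoints of the $\ell/2$ windows containing $J$ at levels $a+\ell/2+1,\dots,a+\ell$. Each checkpoint lies before or after $J$.

Define the *filter* $F_J$ as the set of queries $q$ satisfying at least one of the following:

1. At some checkpoint after $J$, the query $q$ probes a cell that was last probed during $J$.
2. At three quarters or more of the checkpoints, the answer to $q$ is *consistent with $J$*. This means "no" at a checkpoint before $J$ and "yes" at a checkpoint after $J$.

Simulating queries that avoid a window's cells follows [VZ, IP]. The checkpoints make the filter sparse even when the error is constant.

**Lemma 5.**

(a) $F_J$ is determined by the coins, the keys inserted outside $J$ up to the end of $V$, the addresses probed in $J$, the cache at the end of $J$, and the addresses and resulting contents of the probes in $J$ with level in $(a,a+\ell]$.

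(b) Fix the insertion sequence, $V$ and $q$. Over the coins and a uniformly random $J\subset V$, we have $\Pr[q\in F_J]\le2^{-\ell/16}$.

(c) Fix the insertion sequence and $J$. If the correct answer to $q$ is "no" before $J$ and "yes" after $J$, then $\Pr[q\in F_J]\ge0.96$.

*Proof.* (a) Simulate the insertions before $J$, skip $J$, and continue to the end of $V$. Whenever an insertion needs a cell last probed in $J$, that last probe has level in $(a,a+\ell]$, so the content is given. At each checkpoint after $J$, we therefore know which cells were last probed in $J$, and we know the contents of all other cells. Simulating $q$ either detects condition 1 or produces all the answers needed for condition 2.

(b) There are fewer than $2^{\ell/2}$ checkpoints in $V$ altogether. Each probe of $q$ at a checkpoint establishes condition 1 for at most one $J$. So condition 1 has probability at most $t_q2^{\ell/2}/2^\ell\le2^{-\ell/4}$.

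For condition 2, fix the coins and choose $J$ by a random descent from $V$. At each of the first $\ell/2$ steps, exactly one direction is consistent with the answer at the current midpoint. By Hoeffding's inequality, condition 2 has probability at most $e^{-\ell/16}\le2^{-\ell/12}$. The two bounds sum to at most $2^{-\ell/16}$.

(c) The expected fraction of wrong answers at the checkpoints is at most $1/100$. Apply Markov's inequality. ∎

## 3. Membership: proof of Theorem 1

Lemma 5 suggests that each band of $\ell$ levels carries $\Omega(\ell)$ bits per key. Adding over disjoint bands gives only $\Omega(\log n)$ bits per key, which is the trivial bound. We show instead that two adjacent bands are *redundant* by $\Omega(\ell)$ bits per key. These redundancies add up over all $\log\kappa$ scales of $\ell$. The scheme is in the spirit of Tao's entropy decrement argument [Tao].

### 3.1 The potential

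Insert $n$ independent uniform keys. We may assume $t_u\le\log\log n/B$, since otherwise we are done. For a window $J$ and a set $Q$ of levels, define:

- $X_{<J}$: the sequence of keys before $J$.
- $S_J$: the unordered multiset of keys in $J$.
- $\Lambda_J$: for each insertion in $J$, the addresses and levels of its probes, in order.
- $W_J^Q$: the contents left by the probes in $J$ with level in $Q$, in order.

Encode $\Lambda_J$ using one bit per insertion and $O(\log n)$ bits per probe, and let $\lambda_J$ be the expected length. Then $H(\Lambda_J)\le\lambda_J$, and $\lambda_J$ is additive over subwindows. Since $B\ge\log n$, the windows of any one level satisfy
$$\sum_J\lambda_J=O(n\log\log n).\tag{3}$$

Define
$$\Psi(Q,a)=\sum_{J\text{ of level }a}\Big[H(W_J^Q\mid X_{<J},\Lambda_J)+H(W_J^Q\mid X_{<J},\Lambda_J,S_J)\Big].$$
This is at most $2b$ times the expected number of probes with level in $Q$. Since $\Lambda_J$ specifies how the probes interleave,
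$$\Psi(Q\cup Q',a)\le\Psi(Q,a)+\Psi(Q',a).\tag{4}$$

**Lemma 6.** Let $C$ be a large constant, and let $\ell\ge C\log(t_q\log n)$ be even. Suppose $a-\ell\ge a_0$ and $a+\ell\le\log n$. For $Q=(a,a+\ell]$,
$$\Psi(Q,a-\ell)\le\Psi(Q,a)-n\ell/50.$$

The two terms of $\Psi$ handle two possibilities. If information about a key is written long after the key arrives, the first term drops when the windows are refined. If it is written promptly, it reveals when the key arrived, and the second term drops.

*Proof.* Fix $J$ of level $a$, and condition on $X_{<J}$ throughout. Split $J$ into $k=2^\ell$ subwindows $J_1,\dots,J_k$ of $m$ keys each. Write $X_i,S_i,\Lambda_i,W_i$ for the key sequence of $J_i$ and for $S_{J_i},\Lambda_{J_i},W^Q_{J_i}$. Write $X,S,\Lambda,W$ for the same objects for $J$. Note that $(X_{\le i},\Lambda_i)$ determines $W_i$.

The contributions of $J$ to the two potentials are $\alpha+\alpha'$ and $\sum_i(\alpha_i+\alpha_i')$, where
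$$\alpha=H(W\mid\Lambda),\qquad \alpha'=H(W\mid\Lambda,S),$$
$$\alpha_i=H(W_i\mid X_{<i},\Lambda_i),\qquad \alpha_i'=H(W_i\mid X_{<i},\Lambda_i,S_i).$$

Let $\Pi_i=(W_i,\Lambda_i)$. Let $\Pi$ consist of $W$, $\Lambda$, the cache at the end of $J$, and all keys after $J$. Then $\Pi$ determines every $\Pi_i$, and by Lemma 5(a) it determines $F_J$. Put
$$\delta_i=I(X_i;\Pi\mid X_{<i},\Pi_i).$$

**Step 1: two chain rules.** The keys after $J$ are independent of $X$, and $I(X_i;\Pi_i\mid X_{<i})\ge\alpha_i$. Hence
$$\sum_i(\alpha_i+\delta_i)\le I(X;\Pi)\le\alpha+\lambda_J+Mw,\tag{5}$$
$$\sum_iI(X_i;\Pi_i\mid S,X_{<i})\le I(X;\Pi\mid S)\le\alpha'+\lambda_J+Mw.\tag{6}$$

**Step 2: resampling the filter.** Using fresh randomness, draw $F_i'$ from the conditional distribution of $F_J$ given $(X_{\le i},\Pi_i)$. Put
$$\tau_i=I(S_i;F_i'\mid S,X_{<i}).$$
Given $(X_{\le i},\Pi_i)$, the set $F_i'$ is independent of $X_{>i}$. So
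$$I(X_i;F_i'\mid S,X_{<i},\Pi_i)\le I(X_{\ge i};F_i'\mid X_{<i},\Pi_i)=I(X_i;F_J\mid X_{<i},\Pi_i)\le\delta_i.$$

Let $S_{>i}$ be the multiset of keys in $X_{>i}$. It is independent of $X_{\le i}$, so
$$\begin{aligned}I(X_i;\Pi_i,F_i'\mid S,X_{<i})&\ge\tau_i+I(X_i;\Pi_i\mid S_i,S_{>i},X_{<i})\\&\ge\tau_i+I(X_i;\Pi_i\mid S_i,X_{<i})\ \ge\ \tau_i+\alpha_i'.\end{aligned}$$
Subtracting gives $I(X_i;\Pi_i\mid S,X_{<i})\ge\tau_i+\alpha_i'-\delta_i$. Substitute this into (6) and add (5). The $\delta_i$ cancel, leaving
$$\alpha+\alpha'-\sum_i(\alpha_i+\alpha_i')\ge\sum_i\tau_i-2\lambda_J-2Mw.\tag{7}$$

**Step 3: the resampled filter reveals arrival times.** Fix $i\le k/2$. Put $r=k-i+1$ and $\gamma=2^{\ell/16}$, so that $\gamma\le r$. Let $\rho(F)=|F|/2^w$ and $\rho_J=\mathbb E\rho(F_J)$.

The pair $(X_i,F_i')$ has the same distribution as $(X_i,F_J)$. A given key of $J$ also occurs before $J$ with probability $o(1)$. By Lemma 5(c), counting with multiplicity,
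$$\mathbb E|S_i\cap F_i'|\ge0.9m.$$

Let $N$ be the number of keys of $X_{>i}$ that lie in $F_i'$. We have
$$I(F_i';X_{>i})\le I(X_{\le i},\Lambda_i;X_{>i})\le\lambda_{J_i}.$$
Fact 4 with $f=2^N/(1+\rho(F_i'))^{(r-1)m}$ therefore gives
$$\mathbb EN\le\lambda_{J_i}+2rm\rho_J.$$

Given $(S,X_{<i})$, the multiset of the remaining $rm$ keys is known, and $S_i$ is a uniformly random selection of $m$ of them. Let $\mu$ be the fraction of these $rm$ keys that lie in $F_i'$, so $\mu\le(m+N)/(rm)$. By Maclaurin's inequality, the average product of $m$ entries selected from a list of nonnegative numbers is at most the $m$-th power of the list's mean. So Fact 4 applies, conditionally on $(S,X_{<i})$, to
$$f=\gamma^{|S_i\cap F_i'|}/(1+\gamma\mu)^m.$$
It yields
$$\tau_i\ge0.9m\log\gamma-2\gamma m\,\mathbb E\mu\ge\frac{0.9\,m\ell}{16}-2m-2\lambda_{J_i}-4\gamma m\rho_J.$$

**Step 4: summing.** Use this bound for $i\le k/2$, and $\tau_i\ge0$ for the other $i$. Sum (7) over all $J$. Lemma 5(b) gives $\sum_J\gamma\rho_J|J|\le n$. Together with (3) and $Mw\le|J|$, this shows that the potential drops by at least
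$$n\ell/40-O(n\log\log n)\ge n\ell/50.\qquad∎$$

### 3.2 Adding the scales

Let $L=\Theta(\log n)$ be the largest power of two that is at most $\log n-a_0$. Let $\ell_0$ be the smallest power of two that is at least $C\log(t_q\log n)$. For $\ell=\ell_0,2\ell_0,\dots,L$, partition $(a_0,a_0+L]$ into bands $(a,a+\ell]$, and put
$$\Phi(\ell)=\sum_{\text{bands }(a,a+\ell]}\Psi\big((a,a+\ell],a\big).$$

For adjacent bands $Q'=(a-\ell,a]$ and $Q=(a,a+\ell]$, inequality (4) and Lemma 6 give
$$\Psi(Q'\cup Q,a-\ell)\le\Psi(Q',a-\ell)+\Psi(Q,a)-n\ell/50.$$
Summing over the $L/(2\ell)$ pairs gives $\Phi(2\ell)\le\Phi(\ell)-nL/100$. Each probe has only one level, so $\Phi(\ell_0)\le2bnt_u$. Also $\Phi(L)\ge0$. Therefore
$$2bt_u\ge\frac L{100}\log\frac L{\ell_0}.$$
Here $b=\Theta(BL)$ and $L/\ell_0=\Theta(\kappa)$, and $\kappa$ exceeds any desired constant when $c$ is small. Theorem 1 follows. ∎

## 4. Ordered search: proof of Theorem 2

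Our keys come in clusters that share a prefix, and each cluster lasts for one window. To answer queries, the structure must bring together the few bits that follow the shared prefix. We arrange that a short subwindow cannot tell which of its keys belong to these clusters, or where the shared prefixes end. It must then pass on a constant fraction of *all* its input bits. This happens at $\Theta(\kappa)$ disjoint time scales.

### 4.1 A sampling lemma

We need a variant of entropy sampling (compare [NZ]). In our version, the sample positions may be slightly correlated with the source, and the data preceding each sample may be revealed.

**Lemma 7.** Let $U=(U_1,\dots,U_h)$, where each $U_k$ is a sequence of $d$ symbols of $\ell$ bits. Let $T$ be uniform on $[d]^h$, and suppose $I(T;U,G)\le\theta h$ for a random variable $G$ and some $\theta\le1$. Let $Y_k=U_k[T_k]$, and let $Z_k$ be a function of $(G,T_k,U_k[{<}T_k])$. Then
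$$H(Y\mid G,T,Z)\ge\frac1dH(U\mid G,T,Z)-h(2+\ell\sqrt\theta).$$

*Proof.* Put $G_k=(G,U_{<k},T_{>k},Z_{>k})$ and $\iota_k=I(T_k;U,G,T_{>k})$. By the chain rule, $\sum_k\iota_k\le\theta h$.

Changing a joint distribution by total variation distance $\zeta$ changes the conditional entropy of an $\ell$-bit variable by at most $\zeta\ell+1$. To see this, couple the two distributions and condition on whether they agree.

By Pinsker's inequality, $(T_k,U_k,G_k)$ is within distance $\sqrt{\iota_k}$ of the distribution in which $T_k$ is independent of $(U_k,G_k)$. Under that distribution, the chain rule gives $H(Y_k\mid G_k,T_k,U_k[{<}T_k])=H(U_k\mid G_k)/d$. Under the true distribution, therefore,
$$H(Y_k\mid G_k,T_k,U_k[{<}T_k])\ge\frac1dH(U_k\mid G_k)-\ell\sqrt{\iota_k}-1.\tag{8}$$

Conditioning also on $T_{<k}$ lowers the left side by at most
$$e_k=I(U_k;T_{<k}\mid G_k,T_k,Z_k).$$
To bound these losses, let $u_k=H(U\mid G_k,T_k,Z_k)$ and $u_{h+1}=0$. Then
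$$\begin{aligned}u_k&=H(U_k\mid G_k,T_k,Z_k)+H(U\mid G,U_{\le k},T_{\ge k},Z_{>k})\\&\ge H(U_k\mid G_k,T_k,Z_k)+u_{k+1}-\iota_k.\end{aligned}$$
So $\sum_kH(U_k\mid G_k,T_k,Z_k)\le u_1+\theta h$. On the other hand,
$$u_1=H(U\mid G,T,Z)=\sum_kH(U_k\mid G_k,T_k,Z_k,T_{<k}).$$
It follows that $\sum_ke_k\le\theta h$.

Finally, $(G_k,T_{\le k},U_k[{<}T_k])$ determines $(G,T,Z,Y_{<k})$. Thus $H(Y\mid G,T,Z)$ is at least the sum of the right sides of (8), minus $\theta h$. Now use $\sum_kH(U_k\mid G_k)\ge H(U\mid G,T,Z)$ and $\sum_k\sqrt{\iota_k}\le h\sqrt\theta$. ∎

### 4.2 The hard distribution

For a large constant $C$, set
$$\ell=2\lceil C\log(t_q\log n)\rceil,\quad K=\Big\lfloor\frac{\log n-a_0}{\ell}\Big\rfloor,\quad D=\Big\lfloor\frac w{4\ell}\Big\rfloor,\quad R=\log^6n.$$
Then $K=\Theta(\kappa)$ and $R\le2^{\ell/32}$. When $c$ is small, $K$ and $D$ exceed any desired constant.

View a key as a *header* of $w-D\ell\ge1.5\log n$ bits, followed by $D$ *symbols* of $\ell$ bits each. A *random stem* is obtained by choosing $p\in[D]$ uniformly and then taking a uniform header followed by $p-1$ uniform symbols.

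Let $g$ be the power of two in $[2K,4K)$. Divide the insertion sequence into *groups* of $g$ consecutive slots. There are $K$ *scales* $j=0,\dots,K-1$, and we put $a_j=a_0+j\ell$. The keys are generated as follows, with all choices independent.

1. For each scale $j$ and each window $V$ of level $a_j+\ell$, draw a table $P_V$ of random stems with $2^{a_j}/g$ rows and $R$ columns.
2. In each group, assign the $K$ scales to distinct, uniformly random slots. The other slots receive uniform keys.
3. To fill a slot of scale $j$, suppose its group is the $k$-th group of its level-$a_j$ window, and let $V$ be the enclosing window of level $a_j+\ell$. Choose a uniform entry of row $k$ of $P_V$, and extend it to a key with uniform bits.

Suppose for contradiction that $t_u\le\eta K/B$ for a small constant $\eta>0$. Constants in $O(\cdot)$ below do not depend on $\eta$. Since $K\ell\le\log n\le B$, we also have $t_u\le\eta/\ell$.

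Choose a scale $j$ for which the expected number of probes with level in $(a_j,a_j+\ell]$ is at most $nt_u/K$. Write $a=a_j$, $m=2^a$ and $h=m/g$. Let $J$ be a uniformly random window of level $a$, let $V$ be the enclosing window of level $a+\ell$, and let $P=P_V$.

From now on, entropies are conditioned on a variable $\Gamma$. It consists of the coins, $J$, the keys before $V$, and the slots and values of the keys in $J$ that belong to scales other than $j$.

Each of the $h$ groups of $J$ has $g'=g-K+1\ge g/2$ remaining slots. Put $d=g'D$, and define:

- $X=(X_1,\dots,X_h)$: the keys in these slots, listed by group.
- $U_k$: the $d$ symbols of $X_k$, listed key by key.
- $Z_k$: the stem used by the scale-$j$ key of group $k$.
- $T_k\in[d]$: the position in $U_k$ of the symbol following that stem.
- $Y_k=U_k[T_k]$: that symbol.
- $\beta$: the table $P$ together with the keys of $V$ outside $J$.
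- $\xi$: the choices of slots, columns and uniform bits that generate $X$ from $P$.

Given $\Gamma$, the table $P$ has its original distribution, $\xi$ is independent of $\beta$, and $T$ is uniform on $[d]^h$.

### 4.3 What enters and leaves the window

Let the *advice* $A$ consist of:

- the cache at the start of $J$;
- the addresses and contents, at that moment, of the cells probed both in $J$ and earlier in $V$;
- the set of indices of the probes in $J$ with level in $(a,a+\ell]$.

Let the *message* $W$ consist of:

- all addresses probed in $J$;
- the cache at the end of $J$;
- the addresses and resulting contents of the probes in $J$ with level in $(a,a+\ell]$.

The variable $\Gamma$ determines the disk at the start of $V$. Given $\Gamma$, the pair $(X,A)$ therefore determines the execution of $J$, and hence $W$. By Lemma 5(a), $(\beta,W)$ determines $F_J$.

**Lemma 8.** $H(A\mid\beta)=O(\eta h)$, and $H(A)$ and $H(W)$ are both $O(\eta mw)$.

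*Proof.* Summed over all $J$, the size of each of the two sets in $A$ equals the number of probes with level in $(a,a+\ell]$. So each set has expected size at most $mt_u/K$. The expected numbers of probes in $J$ and in $V$ are at most $mt_u$ and $2^\ell mt_u$.

For a random subset $E$ of $[N]$,
$$H(E\mid N)\le2\ell\,\mathbb E|E|+2^{1-2\ell}\,\mathbb EN.$$
This follows by comparison with the distribution that gives $E$ probability $2^{-2\ell|E|}/(1+2^{-2\ell})^N$.

Given $\beta$, the state at the start of $J$ is known. To specify $A$, it then suffices to give a subset of the cells probed earlier in $V$, the number of probes in $J$, and a subset of those probes. Using $2^\ell\ge K$ and $t_u\le\eta/\ell$,
$$H(A\mid\beta)=O\big(\ell mt_u/K+2^{-\ell}mt_u+\log n\big)=O(\eta m/K)=O(\eta h).$$

The encoding of the index set does not use $\beta$. Writing out all other parts of $A$ and $W$ explicitly takes $O(bmt_u/K+wmt_u+Mw)=O(\eta mw)$ bits in expectation. ∎

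### 4.4 The window cannot locate the relevant symbols

**Lemma 9.** $I(T;X,A)=O(\eta h)$.

*Proof.* We remove the advice by a moment argument, as in [IK, CGLQ]. Fix $\Gamma$, and average over it at the end. For each value $\omega$ of $A$, put
$$\sigma_\omega(x,t)=d^h\Pr[T=t\mid X=x,A=\omega],\qquad\varphi_\omega(P)=\mathbb E_\xi\,\sigma_\omega(X,T).$$
Set $\sigma_\omega=1$ when the conditioning event is null. Then $I(T;X,A)=\mathbb E\log\sigma_A(X,T)$. Since $\xi$ is independent of $\beta$, Fact 4 conditioned on $\beta$ gives
$$\mathbb E\log\frac{\sigma_A(X,T)}{\varphi_A(P)}\le H(A\mid\beta).\tag{9}$$

Let $s=\log^3n$. We claim that for every fixed $\omega$,
$$\mathbb E_P\big[\varphi_\omega(P)^s\big]\le(1+ds/R)^{hs}.\tag{10}$$
The left side is the expected product of $\sigma_\omega(X,T)$ over $s$ independent copies of $\xi$ that share one table $P$. Expose the copies one at a time, together with the table entries they use.

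In the current copy, let $E$ be the set of groups that choose an already exposed entry. Each group does so independently, with probability at most $s/R$. For $k\notin E$ the stem is fresh, so $X_k$ and $T_k$ are independent and uniform.

Now condition on the earlier copies, and on $E$, $X$ and $(T_k)_{k\in E}$. The other coordinates of $T$ remain uniform. Since $\sum_t\sigma_\omega(X,t)=d^h$, the conditional expectation of $\sigma_\omega(X,T)$ is at most $d^{|E|}$. Given the earlier copies, $\mathbb E\,d^{|E|}\le(1+ds/R)^h$. This proves (10).

By (10) and Fact 4,
$$s\,\mathbb E\log\varphi_A(P)\le H(A)+hs\log(1+ds/R).$$
Combining this with (9),
$$I(T;X,A)\le H(A\mid\beta)+H(A)/s+h\log(1+ds/R).$$
Both $d$ and $mw/h=gw$ are $O(\log^2n)$. By Lemma 8, the first term is $O(\eta h)$ and the other two are $o(h)$. ∎

### 4.5 The contradiction

Let $G$ consist of $\Gamma$, $A$, $W$ and all headers in $X$. Given $\Gamma$, it is a function of $(X,A)$. We bound $H(Y\mid G,T,Z)$ from both sides.

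**Lower bound.** Given $T$, $Z$, $\beta$ and the headers, the symbols of the $h(g'-1)$ uniform keys are still uniform. By Lemma 8,
$$H(U\mid G,T,Z)\ge h(g'-1)D\ell-H(A\mid\beta)-H(W)\ge h(g'-1)D\ell-O(\eta mw).$$
By Lemma 9, we can apply Lemma 7 with $\theta=O(\eta)$. Since $mw=O(hd\ell)$, we obtain
$$H(Y\mid G,T,Z)\ge h\ell\Big(1-\frac1{g'}-\frac2\ell-O(\sqrt\eta)\Big).\tag{11}$$

**Upper bound.** Consider the prefix query $Z_kY_k$, the concatenation of the stem and the next symbol. Its correct answer after $J$ is "yes".

An earlier key can have this prefix in only two ways. It may use the same table entry and have the same next symbol, which has probability at most $2^\ell\cdot R^{-1}\cdot2^{-\ell}$ in total. Or an independent header may coincide, which has probability at most $n^{-1/2}$ in total. So with probability $1-o(1)$, the correct answer before $J$ is "no".

Let $\mathcal L_k=\{y\in\{0,1\}^\ell:Z_ky\in F_J\}$. By Lemma 5(c), $\Pr[Y_k\in\mathcal L_k]\ge0.9$.

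At most $R2^\ell$ queries consist of an entry of row $k$ of $P$ followed by one symbol. They do not depend on the coins or on the choice of $J$ within $V$. So Lemma 5(b) gives
$$\mathbb E|\mathcal L_k|\le R\,2^{\ell}\,2^{-\ell/16}\le2^\ell/\gamma,\qquad\text{where }\gamma=2^{\ell/32}.$$

The symbol $Y_k$ is uniform. Apply Fact 4 with
$$f(\mathcal L,y)=\frac{1+\gamma\,\mathbf 1[y\in\mathcal L]}{1+\gamma|\mathcal L|2^{-\ell}}.$$
It gives $I(Y_k;\mathcal L_k)\ge0.9\ell/32-1\ge\ell/40$. Since $(\beta,W,Z)$ determines every $\mathcal L_k$,
$$H(Y\mid G,T,Z,\beta)\le\tfrac{39}{40}h\ell.$$

It remains to remove $\beta$. The pair $(Y,G)$ is a function of $(X,A,T)$. Given $(T,Z)$, the remaining bits of $X$ are uniform and independent of $\beta$. Hence
$$I(Y;\beta\mid G,T,Z)\le I(X;\beta\mid A,T,Z)\le I(X;\beta,A\mid T,Z)\le H(A\mid\beta).$$
By Lemma 8,
$$H(Y\mid G,T,Z)\le\tfrac{39}{40}h\ell+O(\eta h).\tag{12}$$

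When $\eta$ is small and $K$ and $\ell$ are large, (11) contradicts (12). Thus $t_u>\eta K/B=\Omega(\kappa/B)$. ∎

## 5. The matching dictionary: proof of Theorem 3

For $t_q\le\log^4n$, use (1) with $\lambda=\log\log n$. Otherwise let $\ell=\lfloor\frac13\log t_q\rfloor$ and $\Delta=2^\ell$. Let $r$ be the smallest power of two with $\Delta^r\ge n$. Then $r=O(\kappa)$, $r\ell=O(\log n)$, and $r\le\log n\le\Delta/2$. We use the merge schedule of the "character queue" of [CFS], with a much larger fan-out.

**Structure.** Append every update to a log, recording deletions as tombstones. Impose a $\Delta$-ary tree on the log, in which a node of height $j\le r$ covers $b\Delta^j$ consecutive updates.

Keep in cache an $(r+2)$-wise independent hash function with $O(\log n)$ output bits. For $i\le2r$, the *$i$-fingerprint* of a key is the first $\lceil\log b\rceil+(i+2)\ell$ bits of its hash.

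For a node $v$ of height $j\le i$, let $\mathrm{List}(v,i)$ be the sorted multiset of the $i$-fingerprints of its updates. Store the differences using Elias codes, starting each block with a full fingerprint. By concavity of the logarithm, this takes $O((i-j+1)\ell)$ bits per entry for every input. Each list can therefore have a fixed disk location. Each list has at least $b$ entries, so rounding to whole blocks costs only a constant factor.

**Updates.** For $j\ge1$, let $s(j)$ be the largest power of two dividing $j$, and let $s(0)=2r$. When a node $v$ of height $j$ becomes complete, put $s=s(j)$ and do the following.

1. Build $\mathrm{List}(v,j+s)$. At a leaf, sort the fingerprints. Otherwise, merge the lists $\mathrm{List}(u,j+s)$ of the descendants $u$ of height $j-s$.
2. By successive truncation, build $\mathrm{List}(v,j+s')$ for $s'=s/2,s/4,\dots,1$, and then for $s'=0$.

The lists needed in step 1 exist because $s(j-s)\ge2s$. The merge takes $O(1+s\ell/\log(M/B))$ passes, each moving $O(s\ell)$ bits per entry. Step 2 moves $O(s\ell)$ bits per entry in total.

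At most $r/s$ positive heights have $s(j)=s$. So the number of bits moved per update is
$$\sum_{s=1,2,4,\dots,r}\frac rs\cdot O\Big(s\ell\Big(1+\frac{s\ell}{\log(M/B)}\Big)\Big)=O\big(\log n\cdot(\log\kappa+\log_{M/B}n)\big).$$
This also covers sorting the leaves. Dividing by $b$ gives the update bound.

**Lookups.** To look up $x$, first scan the incomplete leaf. Then search the $O(r\Delta)$ maximal complete nodes depth first, always from newest to oldest.

To *test* a node $v$ of height $j$, binary search $\mathrm{List}(v,j)$ for the $j$-fingerprint of $x$. If it is present, search the children of $v$, or scan $v$ if it is a leaf. Stop at the first update to $x$ that is found. Every node containing $x$ passes its test, so the answer is always correct. A test or a leaf scan costs $O(\log n)$ I/Os.

The tested nodes that contain $x$ lie on one path. Hence there are $O(r\Delta)$ maximal tested nodes that do not contain $x$, and they do not depend on the hash function. Fix one of them, $v_1$. Call a node $u$ in its subtree *live* if every node on the path from $v_1$ to $u$ passes its test.

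Each live $u$ has a witness sequence, built as follows. Given $v_i$, choose a key $y_i$ in $v_i$ that makes its test pass.

- If $y_i$ occurs in $u$, let $o_i$ be such an occurrence, and stop.
- Otherwise, let $v_{i+1}$ be the highest node on the path to $u$ that does not contain $y_i$. Let $o_i$ be an occurrence of $y_i$ in the parent of $v_{i+1}$, and continue.

There are at most $r+1$ keys $y_i$. They are distinct and differ from $x$, so their collisions with $x$ are independent.

Given $v_i$, the collision probabilities sum to at most $\Delta^{-2}$ over all choices of $o_i$. Given $o_i$, there are at most $r\Delta$ choices for $v_{i+1}$ and at most $r+1$ choices for $u$. The expected number of live nodes is therefore at most
$$(r+1)\sum_{i\ge1}\Delta^{-2i}(r\Delta)^{i-1}\le\frac{2(r+1)}{\Delta^2}=O(1/\Delta).$$
Each live node causes at most $\Delta$ further tests or one leaf scan. So the expected lookup cost is $O(r\Delta\log n)=O(\Delta^3)=O(t_q)$. ∎
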